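\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[prop]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HF}{\widehat{HF}}
\newcommand{\PD}{\operatorname{PD}}

\title[Liouville cobordisms do not preserve tightness]{Liouville cobordisms with three-handles\\ do not preserve tightness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Gay constructed symplectic cobordisms containing three-handles from tight contact $3$-manifolds to overtwisted ones. His cobordisms and their later generalizations are not exact. Wand proved that Weinstein cobordisms preserve tightness, and it has been conjectured that exact (Liouville) cobordisms do too. We disprove this conjecture. In fact, the symplectization of every closed connected contact $3$-manifold splits along a tight hypersurface into two Liouville cobordisms. As a result, there are tight contact $3$-manifolds with a connected Liouville cobordism to every nonempty closed contact $3$-manifold. We also obtain a Liouville version of Gay's cobordism from a tight manifold to two solid tori.
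\end{abstract}

\maketitle

\section{Introduction}

Contact structures are positive and cooriented. A \emph{Liouville} (or \emph{exact}) \emph{cobordism} from $(M_-,\xi_-)$ to $(M_+,\xi_+)$ is a compact $4$-manifold $W$, with $\partial W=M_+\sqcup(-M_-)$, together with a $1$-form $\lambda$ satisfying three conditions: $d\lambda$ is symplectic, $\xi_\pm=\ker\lambda|_{M_\pm}$, and the Liouville field $Z$, defined by $\iota_Zd\lambda=\lambda$, points in along $M_-$ and out along $M_+$. For a \emph{strong} cobordism, the primitive $\lambda$ need only exist near the boundary. Cobordisms of either kind can be composed, after rescaling and inserting a piece of a symplectization.

\subsection{Previous results}
For $0<a\le1$, let $T_a$ be the solid torus $S^1\times\{p\le a\}$ with the contact form $\cos(\pi p)\,d\phi+\sin(\pi p)\,dq$. Here $\phi\in S^1$, and $(p,q)=(r^2/2,\theta)$ in polar coordinates on the disc.

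Generalizing an example of Eliashberg \cite{El}, Gay \cite[Theorem 1]{Gay} built a symplectic cobordism-with-sides from a tight, sufficiently twisted $T^2\times[0,1]$ to $T_{1/2}\sqcup T_{1/2}$. It necessarily contains a three-handle, and its Liouville field is defined only near the bottom and the sides. He deduced that contact manifolds of Giroux torsion at least $2$, many of which are tight, are strongly cobordant to overtwisted ones. Wendl \cite{We} extended this to planar torsion. He showed that every closed connected contact $3$-manifold with planar torsion has a connected strong cobordism to every closed contact $3$-manifold. The handle attachments were generalized further in \cite{MNW,LVW}.

These constructions do not give exact cobordisms from tight to overtwisted manifolds. In the exact case the following was known.

\begin{itemize}
\item A connected \emph{overtwisted} manifold has a Stein cobordism to every connected contact $3$-manifold (Etnyre--Honda \cite[Theorem 1.2]{EH}). The $h$-principle of Eliashberg--Murphy \cite{EM} for Liouville cobordisms also needs an overtwisted negative end.
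\item There is no Weinstein cobordism from a closed tight manifold to an overtwisted one (Wand \cite{Wa}).
\item If $M$ has a Liouville cobordism to an overtwisted manifold, then every Reeb flow on $M$ has a contractible closed orbit (Hofer \cite{Ho}; see \cite[\S1.1]{We}). Every nondegenerate Reeb flow has an unknotted one (Cioba--Wendl \cite{CW}).
\item There are tight manifolds with vanishing contact homology (Avdek \cite{Av}, Avdek--Li--Zhou \cite{ALZ}). These examples have nonzero Ozsv\'ath--Szab\'o invariant, which rules out a cobordism to an overtwisted manifold \cite[\S1.1]{We}.
\end{itemize}

Wendl noted that ``there is no known example of an exact cobordism from anything tight to anything overtwisted'' \cite[\S1.1]{We}. The conjecture that there is none, that is, that Wand's theorem extends to Liouville cobordisms, is stated in \cite[\S1.2]{CW}. To my knowledge it has remained open.

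\subsection{New results}
Call a Liouville cobordism \emph{trivial over} a set $G\subset M_+$ if every backward Liouville trajectory starting on $G$ reaches $M_-$. It is then also trivial over a neighbourhood of $G$.

\begin{mainthm}\label{A}
Let $(M,\xi=\ker\alpha)$ be any closed connected contact $3$-manifold, tight or overtwisted. For every sufficiently large integer $m$ there are a compactly supported function $h$ on $\R\times M$ and a closed connected hypersurface $M'\subset\R\times M$, separating the two ends, with the following properties.
\begin{enumerate}
\item The Liouville field of $\lambda'=e^t\alpha-dh$ is transverse to $M'$ and points towards the upper end. Put $\xi'=\ker\lambda'|_{M'}$. Then, for large $\tau$, the hypersurface $M'$ cuts $[-\tau,\tau]\times M$ into Liouville cobordisms
\[
V\colon (M,\xi)\to(M',\xi'),\qquad W\colon (M',\xi')\to(M,\xi).
\]
\item The contact structure $\xi'$ is tight.
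\item $H_3(W,M';\Z)\cong\Z^m$ and $b_1(M')\ge m$. In particular, every handle decomposition of $W$ on $M'$ has at least $m$ three-handles.
\end{enumerate}
Given a link $G\subset M$, one can arrange that $W$ is trivial over $G$.
\end{mainthm}

Taking $M$ overtwisted disproves the conjecture. The theorem says more. Any invariant of closed connected contact $3$-manifolds that is monotone under Liouville cobordisms attains all of its values on tight manifolds. So no such invariant characterizes tightness.

The next result is the exact counterpart of the closed-manifold results of Gay and Wendl.

\begin{maincor}\label{B}
There are infinitely many pairwise non-diffeomorphic closed connected tight contact $3$-manifolds, each of which has a connected Liouville cobordism to every nonempty closed contact $3$-manifold, connected or not.
\end{maincor}

Finally, here is the exact counterpart of Gay's main theorem.

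\begin{mainthm}\label{C}
For every $n\ge2$ there are a compact connected tight contact $3$-manifold $Q_n$, bounded by $n$ tori, and a connected symplectic cobordism-with-sides from $Q_n$ to the disjoint union of $n$ copies of $T_{1/2}$, with a Liouville field defined on the whole cobordism. This field points in along the bottom and out along the top, induces the given contact structures on both, and is nowhere zero and tangent along the sides.
\end{mainthm}

Two features of Gay's cobordism cannot survive in any exact version. Closed symplectic spheres are excluded by Stokes' theorem. Also, the bottom cannot be a Giroux torsion layer. Otherwise a highly twisted tight $3$-torus would be Liouville cobordant to an overtwisted manifold, contrary to Hofer's theorem.

\subsection{Method and sources}
In Section \ref{s:cap} we construct an exact Lagrangian cap \emph{of genus zero} for four parallel copies of a Legendrian knot $K$, two of them stabilized. The hypersurface $M'$ runs around a neighbourhood of such caps (Section \ref{s:split}). Since the cap has genus zero, contact-framed surgery on $K\subset M'$ creates a nonseparating sphere. Hence the map on twisted Heegaard Floer homology induced by Legendrian surgery on $K$ is injective. Choosing $K$ so that this surgery is fillable proves tightness (Section \ref{s:tight}).

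Several ideas come from elsewhere. Exact caps of Legendrian knots were first constructed by Lin \cite{Lin}. The need to match the primitive on different negative ends is emphasized by Chantraine \cite{Ch2}. The passage from a cap to a Liouville cobordism appears in \cite[\S1.2]{CW}, where it is credited to Murphy. Lemma \ref{tube} is modelled on the Legendrian handle slide of Ding--Geiges \cite{DG2}, and Lemma \ref{spiral} uses the rotating zigzag of Colin--Ferrand--Pushkar \cite{CFP}. The use of a nonseparating sphere in the twisted exact triangle follows Ai--Peters \cite{AP}. The cyclic cover in Section \ref{s:cover} is the trick of Eliashberg and Gay \cite{El,Gay}.

\section{An exact cap of genus zero}\label{s:cap}

Let $J=S^1\times\R^2$, with coordinates $x\in\R/2\pi\Z$, $y$, $z$ and contact form $\alpha_0=dz-y\,dx$. Put $\lambda_0=e^t\alpha_0$ on $\R\times J$. Fronts are drawn in the $(x,z)$-annulus. Let
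\[
E_i=\{y=0,\ z=i\},\qquad E=E_1\cup E_2\cup E_3\cup E_4 .
\]

A \emph{Lagrangian cobordism} from a Legendrian link $\Lambda_-$ to a Legendrian link $\Lambda_+$ is a properly embedded Lagrangian surface in $\R\times J$ that equals $\R\times\Lambda_\pm$ for $\pm t\gg0$ and is compact in between. Such surfaces can be concatenated after translation in $t$. A \emph{cap} is a cobordism with $\Lambda_+=\emptyset$. A cap $L$ is \emph{exact} if $\lambda_0|_L=df$ for a function $f$ that vanishes on \emph{all} the ends.

\begin{prop}\label{cap}
There is an exact cap $L\subset\R\times J$, diffeomorphic to a sphere with four punctures, for a Legendrian link $\Lambda$ that is smoothly isotopic to $E$.
\end{prop}

We use two standard constructions of Lagrangian cobordisms \cite{Ch1,BST,DR,EHK}.
\begin{itemize}
\item A Legendrian isotopy from $\Lambda_-$ to $\Lambda_+$ gives a cobordism consisting of cylinders.
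\item Suppose the front of $\Lambda_-$ has two cusps facing each other, $\succ\ \prec$. Let $\Lambda_+$ be obtained by replacing them with two parallel horizontal strands. Then there is a cobordism from $\Lambda_-$ to $\Lambda_+$ with a single saddle.
\end{itemize}

\begin{lemma}\label{tube}
There are single stabilizations $E_1^*$ of $E_1$ and $E_3^*$ of $E_3$, and a Lagrangian cobordism $C$ from $E_1^*\cup E_2\cup E_3^*\cup E_4$ to $E$, with three components: a cylinder from $E_2$ to $E_2$, a cylinder from $E_4$ to $E_4$, and a four-punctured sphere from $E_1^*\cup E_3^*$ to $E_1\cup E_3$.
\end{lemma}

\begin{proof}
We describe a crossingless front in a rectangle by a word, read from left to right, with strands numbered from the top. The letter $l_i$ is a left cusp creating strands $i$ and $i+1$. The letter $r_i$ is a right cusp joining strands $i$ and $i+1$. The saddle move deletes a subword $r_il_i$.

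By Legendrian Reidemeister moves, pull a right cusp out of $E_1$ and a left cusp out of $E_3$, and bring them face to face. The front now meets a small rectangle in the word $r_1l_1$. Add the zigzag $l_1r_2$ to the upper incoming strand, which lies on $E_1$. Add the zigzag $l_2r_3$ to the lower outgoing strand, which lies on $E_3$. This stabilizes each of $E_1$ and $E_3$ once. Now make two saddle moves:
\[
l_1\,r_2\,(r_1\,l_1)\,l_2\,r_3\ \longrightarrow\ l_1\,(r_2\,l_2)\,r_3\ \longrightarrow\ l_1\,r_3 .
\]
In $l_1r_3$, the right cusp joins the two incoming strands and the left cusp creates the two outgoing ones. Sliding these cusps apart gives back $r_1l_1$. So the final link is Legendrian isotopic to $E$, with the same labelling of components.

The first saddle merges two components, and the second splits the result into two. The corresponding part of the cobordism is therefore the union of two pairs of pants along one circle.
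\end{proof}

The next lemma shows that the primitive can be changed at will along a stabilized end.

\begin{lemma}\label{spiral}
Let $O$ be a neighbourhood of the zero section $E_0\subset J$. Each of the two single stabilizations of $E_0$ is Legendrian isotopic in $O$ to a knot $\Sigma$ with the following property. For all $a,c\in\R$ there is an embedded Lagrangian cylinder in $\R\times O$ that equals $\R\times\Sigma$ for $t\ge a$ and for $t\ll0$, and along which the integral of $\lambda_0$ from the lower end to the upper end is $c$.
\end{lemma}

\begin{proof}
For small $\epsilon\neq0$, consider the torus $\Pi\subset O$ with coordinates $(x,s)\in(\R/2\pi\Z)^2$ given by
\[
y=\epsilon(2+\sqrt3\cos s),\qquad z=\epsilon\sqrt3\sin s .
\]
On $\Pi$ we have $y\ne0$ and $dz/y=X'(s)\,ds$, where
\[
X(s)=\int_0^s\frac{\sqrt3\cos u}{2+\sqrt3\cos u}\,du .
\]
Since $\int_0^{2\pi}du/(2+\sqrt3\cos u)=2\pi$, we have $X(s+2\pi)=X(s)-2\pi$. So $\theta=X(s)-x$ is a well-defined map $\Pi\to\R/2\pi\Z$, and
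\[
\alpha_0|_\Pi=y\,d\theta .
\]
Thus $\Sigma=\{\theta=0\}$ is a Legendrian knot winding once around $J$.

The front of $\Sigma$ has exactly two cusps, at $s=\pm\pi/2$. It has no crossings. Indeed, two distinct points with the same $z$ have parameters $s$ and $\pi-s$ with $|s|<\pi/2$. On that interval the function $X(s)-X(\pi-s)$ has derivative
\[
\sqrt3\cos s\left(\frac1{2+\sqrt3\cos s}-\frac1{2-\sqrt3\cos s}\right)<0,
\]
so it decreases strictly from $2\pi$ to $0$ and is never a multiple of $2\pi$. As $s$ increases, the front passes through both cusps upwards if $\epsilon>0$, and downwards if $\epsilon<0$. Hence it is the front of $E_0$ with one zigzag, and the two signs of $\epsilon$ give the two stabilizations. By scaling $(y,z)$, the isotopy to a standard zigzag lies in $O$ when $|\epsilon|$ is small.

On $\R\times\Pi$ use the coordinates $(\rho,s,\theta)$, where $\rho=e^t|y|\in(0,\infty)$. There $\lambda_0=\pm\rho\,d\theta$. For a compactly supported function $g\colon(0,\infty)\to\R$, the set
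\[
\{\theta=g(\rho)\bmod 2\pi\}
\]
is an embedded cylinder. The form $\lambda_0$ restricts on it to the closed form $\pm\rho\,g'(\rho)\,d\rho$, so the cylinder is Lagrangian. The integral of $\lambda_0$ from end to end is $\mp\int g\,d\rho$. This can be any real number, even if $g$ is supported in $\{\rho<e^a\min_\Pi|y|\}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{cap}]
Choose disjoint small neighbourhoods $O_1,O_3$ of $E_1,E_3$ that miss $E_2\cup E_4$. Let $\Sigma_i\subset O_i$ be the representative of $E_i^*$ given by Lemma \ref{spiral}, translated in $z$. Stabilization of a link component is well defined up to Legendrian isotopy. We may therefore assume that the negative end of the cobordism $C$ of Lemma \ref{tube} is
\[
\Lambda=\Sigma_1\cup E_2\cup\Sigma_3\cup E_4 .
\]
This link is smoothly isotopic to $E$.

\emph{Closing the top.} Suppose $C$ is cylindrical for $t\ge b-1$. In the half-plane $\{(t,z):t\ge b\}$, choose an embedded arc $\gamma\subset\{1\le z\le2\}$ from $(b,1)$ to $(b,2)$. Choose another, $\gamma'\subset\{3\le z\le4\}$, from $(b,3)$ to $(b,4)$. We require their interiors to lie in $\{t>b\}$, and $z$ to be constant near their endpoints. The annuli
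\[
\{y=0,\ (t,z)\in\gamma\},\qquad\{y=0,\ (t,z)\in\gamma'\}
\]
are Lagrangian, since $\lambda_0$ restricts on them to $e^tdz$, which is pulled back from an arc.

Their union with $C\cap\{t\le b\}$ is an embedded cap $L_0$ for $\Lambda$. It is obtained from the four-punctured sphere in $C$ by extending two of its ends by annuli, so it is again a four-punctured sphere. The closed form $\lambda_0|_{L_0}$ vanishes on the ends, and the ends generate $H_1(L_0)$. Hence $\lambda_0|_{L_0}=df$, where $f$ is a constant $f_i$ on the $i$th end.

\emph{Matching the two unstabilized ends.} Put $A=\int_\gamma e^tdz$ and $A'=\int_{\gamma'}e^tdz$. By making the arcs reach higher, $A$ and $A'$ can independently be given any sufficiently large values. Integrate $\lambda_0$ along a path that goes up the cylinder of $E_2$, backwards along $\gamma$, through $C$ from $E_1$ to $E_3$, along $\gamma'$, and down the cylinder of $E_4$. This gives
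\[
f_4-f_2=\kappa-A+A',
\]
where $\kappa$ depends only on $C$. Choose the arcs so that $f_2=f_4$, and subtract this constant from $f$.

\emph{Matching the stabilized ends.} Suppose $L_0$ is cylindrical for $t\le a+1$. For $i=1,3$, replace $(-\infty,a]\times\Sigma_i$ by the part in $\{t\le a\}$ of the cylinder of Lemma \ref{spiral} with $c=f_i$. The new pieces lie in $(-\infty,a]\times O_i$, so the resulting cap $L$ is embedded. Its primitive vanishes on all four ends.
\end{proof}

\section{Splitting the symplectization}\label{s:split}

Fix $\delta>0$ and let $N=\{y^2+z^2\le\delta^2\}\subset J$. Translations in $z$ and in $t$, and dilations of $(y,z)$, multiply $\lambda_0$ by positive constants. So they take exact caps to exact caps. Using them, we arrange the following for the cap $L$ of Proposition \ref{cap}.
\begin{itemize}
\item $L\subset\R\times U$, where $U=S^1\times D$ for an open round disc $D$ whose closure lies in $\{0<y^2+z^2<\delta^2\}$.
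\item A smooth isotopy compactly supported in $U$ takes $S^1\times\{\text{four points}\}$ to $\Lambda$.
\item $L$ is cylindrical for $t\le4$.
\end{itemize}
Put $P=L\cap\{t\ge0\}$, a sphere with four holes. Note that the zero section $E_0$ is disjoint from the closure of $U$.

\begin{prop}\label{model}
There are a function $h$ with compact support in $\{t\ge1\}\times U$ and a closed region $R\subset\R\times N$ with the following properties.
\begin{enumerate}
\item $R$ is the union of $\{t\le0\}$ and a thin tubular neighbourhood of $P$, with the corner rounded. It agrees with $\{t\le0\}$ outside a compact subset of $\R\times U$.
\item The Liouville field of $\lambda'=\lambda_0-dh$ points transversely out of $R$ along its upper boundary $N'$.
\item Let $\mu\subset N'$ be a meridian circle of $P$ over an interior point. There is a closed $2$-form $\Omega$ on $R$, compactly supported in $\{t>1\}\times U$, whose restriction to $N'$ is Poincar\'e dual to $\mu$.
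\item The manifold obtained from $N'$ by surgery on $\{0\}\times E_0$ with the contact framing contains an embedded $2$-sphere meeting $\mu$ transversely in one point.
\end{enumerate}
\end{prop}

\begin{proof}
(1) and (2). By the Legendrian neighbourhood theorem there are coordinates $(q,u,w)$ near $\Lambda$, with $q\in\Lambda$, in which $\alpha_0=dw-u\,dq$. Put $p_t=-e^tw$ and $p_q=-e^tu$. Then
\[
\lambda_0=p_t\,dt+p_q\,dq-dp_t .
\]
These are cotangent coordinates near the cylindrical part of $L$. By the relative Weinstein neighbourhood theorem, their restriction over $-1\le t\le3$ extends to a symplectic identification of a thin neighbourhood of $L\cap\{t\ge-1\}$ with a disc bundle in $T^*L$. Write $\lambda_{\rm can}$ for the tautological form. Write $|p|$ for the fibre norm of a metric on $L$ that equals $dt^2+dq^2$ for $t\le3$.

Let $\chi(t)$ be a nonincreasing function equal to $1$ for $t\le1$ and to $0$ for $t\ge2$. On the disc bundle put
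\[
\lambda_1=\lambda_{\rm can}-d(\chi p_t).
\]
The form $\lambda_0-\lambda_1$ is closed, vanishes for $t\le1$, and restricts to $df$ on $L$. So it equals $dh_1$ for a function with $h_1|_L=f$. Because $f$ vanishes on all four ends, $h_1=0$ for $t\le1$. This is where exactness of the cap is used.

Let $h$ be the product of $h_1$ with a cutoff function of $|p|$ that equals $1$ for $|p|\le2\sigma$, where $\sigma>0$ is small. Extend $h$ by zero. Then $\lambda'=\lambda_1$ on $\{|p|\le2\sigma\}$, and $\lambda'=\lambda_0$ on $\{t\le1\}$.

On $\{|p|\le2\sigma\}$ the Liouville field of $\lambda'$ is
\[
Z=Z_{\rm rad}+\chi\,\partial_t-\chi'p_t\,\partial_{p_t},
\]
where $Z_{\rm rad}$ is the fibrewise radial field. Hence
\[
Z(|p|^2)=2|p|^2-2\chi'p_t^2\ge2|p|^2 .
\]
Also $dt(Z)=1$ everywhere on $\{t\le1\}$. So $Z$ points out of $\{t\le0\}\cup\{|p|\le\sigma\}$ along both faces. Near the corner this region is $\{\min(t,|p|-\sigma)\le0\}$. Replace $\min$ by a smoothing whose two partial derivatives are nonnegative and never both zero. Since $t$ and $|p|$ both increase along $Z$, transversality is preserved. This defines $R$.

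Smoothly, $N'$ is the union of $N\setminus\nu(\Lambda)$ and the normal circle bundle of $P$, where $\nu(\Lambda)$ is an open tubular neighbourhood of $\Lambda$.

(3) Take a $2$-form of integral $1$ supported in a small disc in $L\cap\{t>4\}$. Pull it back to $\{|p|\le\sigma\}$, and extend it by zero to $R$.

(4) Join the four points of $D$ to a small circle around the origin by four disjoint arcs in the $(y,z)$-disc. Multiply by $S^1$ and apply the smooth isotopy above. This gives four disjoint annuli, running from the components of $\Lambda$ to contact-framed longitudes of $E_0$. After the surgery they extend to four disjoint discs bounded by $\Lambda$. Let $\Lambda^\sharp$ be the push-off of $\Lambda$ along these discs.

We claim that this framing of $\Lambda$ extends to a nowhere zero normal field on $P$. Embed $N$ in $S^3$ as an unknotted solid torus, so that the circles $S^1\times\{\text{point}\}$ are pairwise unlinked. Then $P$ is a connected orientable surface, properly embedded in the ball $([0,\infty)\times S^3)\cup\{\infty\}$. Its normal Euler number relative to the framing is $\pm\operatorname{lk}(\Lambda,\Lambda^\sharp)$. This is zero, because $\Lambda\cup\Lambda^\sharp$ is isotopic to $S^1\times\{\text{eight points}\}$. The claim follows.

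The normal field gives a copy of $P$ in the circle bundle, with boundary $\Lambda^\sharp$, that meets $\mu$ once. Its union with the four discs, truncated at $\Lambda^\sharp$, is the required sphere.
\end{proof}

\subsection*{Inserting the model}
Let $(Q,\alpha)$ be a compact connected contact $3$-manifold containing disjoint copies $N_1,\dots,N_m$ of $(N,\alpha_0)$. We allow $Q=N$. Extend the $m$ copies of $h$ by zero, and extend the $m$ copies of $R$ by $\{t\le0\}$. This gives a Liouville form $\lambda'=e^t\alpha-dh$ on $\R\times Q$, and a region $R_Q$ whose upper boundary $Q'$ is transverse to the Liouville field.

The hypersurface $Q'$ is connected. Outside the copies $U_j$ of $U$ it coincides with $\{0\}\times Q$ and carries the contact form $\alpha$. For large $\tau$, it cuts $[-\tau,\tau]\times Q$ into a lower part $V_Q$ and an upper part $W_Q$.

\begin{lemma}\label{homology}
$W_Q$ is connected, $H_1(W_Q,Q')=0$, and $H_3(W_Q,Q')\cong\Z^m$.
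\end{lemma}

\begin{proof}
By excision and the exact sequence of a triple,
\[
H_{k+1}(W_Q,Q')\cong H_{k+1}([-\tau,\tau]\times Q,\,V_Q)\cong H_k(V_Q,\{-\tau\}\times Q)\cong H_k(P,\partial P)^{\oplus m}.
\]
Take $k=-1,0,2$.
\end{proof}

\section{Tightness}\label{s:tight}

\subsection{Facts from Heegaard Floer theory}
Let $\mathbb K$ be the universal Novikov field of \cite{AP}. It contains the group ring $\Z[\R]$. For a closed connected oriented $3$-manifold $Y$ and a $1$-cycle $\eta\subset Y$, write $\HF(Y;\eta)$ for Heegaard Floer homology with coefficients in $\mathbb K$ twisted by $\PD[\eta]$. A contact structure $\xi$ has an invariant $c(\xi;\eta)\in\HF(-Y;\eta)$, defined up to a unit. Multiplying $\eta$ by a positive real number only applies an automorphism of $\mathbb K$. We use the following published results.

\begin{itemize}
\item[(F1)] If $\xi$ is overtwisted, then $c(\xi;\eta)=0$. See \cite{OS1} and \cite[Theorem 3.5]{GV}.

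\item[(F2)] If $(X,\omega)$ is a weak filling of $(Y,\xi)$, then the contact invariant with coefficients in $\Z[\R]$ twisted by $[\omega|_Y]$ is non-torsion \cite[Theorem 4.2]{OS2}. Since $\mathbb K$ is flat over $\Z[\R]$, it follows that $c(\xi;\eta)\neq0$ when $[\omega|_Y]$ is a positive multiple of $\PD[\eta]$.

\item[(F3)] If $Y$ contains an embedded sphere $S$ with $\eta\cdot S\ne0$, then $\HF(Y;\eta)=0$ \cite[Proposition 2.2 and its proof]{AP}.

\item[(F4)] Let $K\subset(Y,\xi)$ be a Legendrian knot disjoint from $\eta$. Let $Y_0$ be the result of surgery on $K$ with the contact framing, and let $(Y_{-1},\xi_{-1})$ be the result of Legendrian surgery. There is an exact sequence
\[
\HF(-Y_0;\eta)\longrightarrow\HF(-Y_{-1};\eta)\xrightarrow{\ F\ }\HF(-Y;\eta),
\]
where $F$ is induced by the Weinstein cobordism, turned upside down and twisted by $\PD[\eta\times I]$. This is \cite[Theorem 3.1]{AP} applied to $-Y$.

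\item[(F5)] The map $F$ sends $c(\xi_{-1};\eta)$ to $c(\xi;\eta)$, up to a unit. More precisely, the summand of $F$ for the canonical Spin$^c$ structure does so, and every other summand annihilates $c(\xi_{-1};\eta)$. This is \cite[Theorem 3.6]{GV}, due essentially to \cite{OS1}, with coefficients specialized to $\mathbb K$.
\end{itemize}

\subsection{Proof of Theorem \ref{A}}
There is a Legendrian link $K=K_1\cup\dots\cup K_m\subset M$ on which Legendrian surgery gives a Stein fillable manifold $M_K$. Indeed, $M$ is obtained from the standard $S^3$ by contact $(\pm1)$-surgeries, and each $(+1)$-surgery is cancelled by Legendrian surgery on a push-off \cite{DG1}. Adding components to $K$ keeps $M_K$ Stein fillable, so $m$ can be any sufficiently large integer. After a small contact isotopy, $K$ misses the given link $G$.

Choose disjoint neighbourhoods $N_j$ of the $K_j$, missing $G$, with $(N_j,\alpha,K_j)\cong(N,\alpha_0,E_0)$ for some small $\delta$. Insert the model in each $N_j$, and let $M'$, $V=V_M$ and $W=W_M$ be the result. Then (1) holds and $W$ is trivial over $G$.

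For (3), Lemma \ref{homology} gives $H_3(W,M')\cong\Z^m$. By Lefschetz duality, $H^1(W,\{\tau\}\times M)\cong\Z^m$. This group injects into $H^1(W)$ because $M$ is connected. In turn, $H^1(W)$ injects into $H^1(M')$ because $H_1(W,M')=0$. So $b_1(M')\ge m$.

It remains to prove (2). Since $K$ lies outside the $U_j$, it is also a Legendrian link in $(M',\xi')$. For $0\le j\le m$, let $(Y^j,\xi^j)$ be the result of Legendrian surgery on $K_1\cup\dots\cup K_j\subset M'$. Thus $(Y^0,\xi^0)=(M',\xi')$. Let $\mu_j$ and $\Omega_j$ be the $j$th copies of $\mu$ and $\Omega$, and put
\[
\eta=\mu_1+\dots+\mu_m .
\]
This cycle is disjoint from $K$, so it lies in every $Y^j$.

\emph{Step 1: $c(\xi^m;\eta)\ne0$.} Perform the Legendrian surgeries on $K\subset M$ in small neighbourhoods of $K$, disjoint from the closures of the $U_j$. Then $M_K$ has a contact form $\alpha_K$ that equals $\alpha$ outside these neighbourhoods. The completion of a Stein filling of $M_K$ contains the symplectization $(\R\times M_K,e^t\alpha_K)$.

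The modification in Proposition \ref{model} takes place inside the sets $\R\times U_j$, so it can be made in this symplectization too. The resulting hypersurface is $(Y^m,\xi^m)$. It bounds a Liouville domain $(X,\lambda')$, consisting of the filling up to the level $t=0$ together with the neighbourhoods of the caps. Each $\Omega_j$ extends by zero to a closed form on $X$. For small $\varepsilon$ of either sign, the form
\[
\omega=d\lambda'+\varepsilon(\Omega_1+\dots+\Omega_m)
\]
is symplectic on $X$ and positive on $\xi^m$. Its restriction to $Y^m$ represents $\varepsilon\PD[\eta]$. Now apply (F2).

\emph{Step 2: if $c(\xi^j;\eta)\neq0$, then $c(\xi^{j-1};\eta)\ne0$.} The manifold $Y^{j-1}$ contains an unaltered copy of $N'$ around $K_j$. By Proposition \ref{model}(4), contact-framed surgery on $K_j\subset Y^{j-1}$ gives a manifold containing a sphere that meets $\mu_j$ once. This sphere lies in the $j$th model, so it misses the other $\mu_i$. By (F3), the first group in the sequence (F4) vanishes. Hence
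\[
F\colon\HF(-Y^j;\eta)\to\HF(-Y^{j-1};\eta)
\]
is injective. By (F5), $c(\xi^{j-1};\eta)\neq0$.

Steps 1 and 2 give $c(\xi';\eta)\ne0$. By (F1), $\xi'$ is tight. \qed

\begin{example}
The proof allows $m$ to be the number of components of any nonempty Legendrian link with Stein fillable Legendrian surgery. Take three Legendrian push-offs of the $tb=-1$ unknot in the standard $S^3$. Let $M$ be the result of contact $(+1)$-surgery on two of them, and let $K$ be the third. Then $M$ is the overtwisted $3$-sphere supported by the annulus open book with one left-handed Dehn twist. Legendrian surgery on $K$ gives the standard $S^1\times S^2$, so we may take $m=1$.

The link $\Lambda$ is smoothly a union of four Hopf fibres. Hence $M'$ is a union of two copies of $P\times S^1$, an aspherical graph manifold. It is tight, and it is Liouville cobordant to an overtwisted $S^3$.
\end{example}

\section{Disconnected positive ends}\label{s:cover}

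\begin{lemma}\label{connect}
Let $M_+$ be a nonempty closed contact $3$-manifold and $G\subset M_+$ a link. There is a connected Liouville cobordism, trivial over $G$, from a connected closed contact manifold $M^\flat$ to $M_+$.
\end{lemma}

\begin{proof}
Let $n$ be the number of components of $M_+$. Consider the model $W_N$, with $Q=N$ and $m=1$. Its boundary is the union of $N'$ and the connected set
\[
B=([0,\tau]\times\partial N)\cup(\{\tau\}\times N).
\]
By duality and Lemma \ref{homology}, $H^1(W_N,B)\cong H_3(W_N,N')\cong\Z$. A generator defines a surjection $\pi_1(W_N)\to\Z$ that vanishes on $\pi_1(B)$. It is still surjective on $\pi_1(N')$, because $H_1(W_N,N')=0$.

Let $\widetilde W$ be the associated $n$-fold cyclic cover, with the pulled-back Liouville form. Both $\widetilde W$ and the preimage of $N'$ are connected. The preimage of $B$ consists of $n$ copies of $B$, and near each of them the form is $\lambda_0$.

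Choose a copy of $N$, disjoint from $G$, in each component of $M_+$. In the trivial cobordism $[0,\tau]\times M_+$, replace the $n$ copies of $[0,\tau]\times N$ by $\widetilde W$. The result has the required properties.
\end{proof}

\begin{proof}[Proof of Corollary \ref{B}]
Apply Theorem \ref{A} to a connected overtwisted manifold $M$. As $m\to\infty$ we obtain tight manifolds $M'$ with unbounded first Betti number. Given $M_+$, compose the connected Liouville cobordisms
\[
M'\longrightarrow M\longrightarrow M^\flat\longrightarrow M_+ .
\]
The first is $W$, the second is the Stein cobordism of \cite[Theorem 1.2]{EH}, and the third comes from Lemma \ref{connect}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Collapsing the meridians of $\partial T_1$ gives the standard contact $S^1\times S^2$, in which $\partial T_1$ becomes a transverse circle. Let $M_+$ be the disjoint union of $n$ copies of this manifold, and let $G$ be the union of these circles.

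Take the cobordism $M^\flat\to M_+$ of Lemma \ref{connect}. The backward trajectories from $G$ end on a link $G^\flat\subset M^\flat$. Apply Theorem \ref{A} to $M^\flat$ and $G^\flat$, and compose. This gives a connected Liouville cobordism from a connected tight manifold to $M_+$ that is trivial over a neighbourhood of $G$.

For a large integer $k$, define $a\in(1/2,1)$ by $\cot(\pi a)=-k$. Then $a$ is close to $1$, so the cobordism is trivial over the solid tori $\{p\ge a\}$ around $G$. Remove the trajectories through $\{p>a\}$. What remains is a cobordism-with-sides with a global Liouville field, and its sides are unions of trajectories running from the bottom to the top. It is connected, since we removed a tubular neighbourhood of a submanifold of codimension two. Its bottom $Q_n$ is the exterior of an $n$-component link in a connected tight manifold, so it is connected and tight. Its top consists of $n$ copies of $T_a$.

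Finally, $T_a$ is contactomorphic to $T_{1/2}$. The substitution $q=q'+k\phi$ turns the contact form into
\[
(\cos\pi p+k\sin\pi p)\,d\phi+\sin\pi p\,dq' .
\]
As $p$ runs from $0$ to $a$, the angle of the coefficient vector increases from $0$ to $\pi/2$ with positive derivative. Calling this angle $\pi p'$ gives the required contactomorphism $(\phi,p,q)\mapsto(\phi,p',q')$.
\end{proof}

The cobordisms $W$ of Theorem \ref{A} all require three-handles. This paper does not decide whether Liouville cobordisms built smoothly from one- and two-handles preserve tightness.

\begin{thebibliography}{MNW}

\bibitem[AP]{AP} Y. Ai and T. Peters, \emph{The twisted Floer homology of torus bundles}, Algebr. Geom. Topol. 10 (2010); arXiv:0806.3487.

\bibitem[Av]{Av} R. Avdek, \emph{Combinatorial Reeb dynamics on punctured contact $3$-manifolds}, Geom. Topol. 27 (2023).

\bibitem[ALZ]{ALZ} R. Avdek, Y. Li and Z. Zhou, \emph{Algebraic overtwistedness of contact $(+1)$-surgeries via augmented Floer theories}, arXiv:2610.19333.

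\bibitem[BST]{BST} F. Bourgeois, J. Sabloff and L. Traynor, \emph{Lagrangian cobordisms via generating families: construction and geography}, Algebr. Geom. Topol. 15 (2015).

\bibitem[Ch1]{Ch1} B. Chantraine, \emph{Lagrangian concordance of Legendrian knots}, Algebr. Geom. Topol. 10 (2010).

\bibitem[Ch2]{Ch2} B. Chantraine, \emph{A note on exact Lagrangian cobordisms with disconnected Legendrian ends}, Proc. Amer. Math. Soc. 143 (2015); arXiv:1301.6903.

\bibitem[CW]{CW} A. Cioba and C. Wendl, \emph{Unknotted Reeb orbits and nicely embedded holomorphic curves}, J. Symplectic Geom. 18 (2020); arXiv:1609.01660.

\bibitem[CFP]{CFP} V. Colin, E. Ferrand and P. Pushkar, \emph{Positive isotopies of Legendrian submanifolds and applications}, Int. Math. Res. Not. (2017).

\bibitem[DR]{DR} G. Dimitroglou Rizell, \emph{Legendrian ambient surgery and Legendrian contact homology}, J. Symplectic Geom. 14 (2016).

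\bibitem[DG1]{DG1} F. Ding and H. Geiges, \emph{A Legendrian surgery presentation of contact $3$-manifolds}, Math. Proc. Cambridge Philos. Soc. 136 (2004).

\bibitem[DG2]{DG2} F. Ding and H. Geiges, \emph{Handle moves in contact surgery diagrams}, J. Topol. 2 (2009).

\bibitem[EHK]{EHK} T. Ekholm, K. Honda and T. K\'alm\'an, \emph{Legendrian knots and exact Lagrangian cobordisms}, J. Eur. Math. Soc. 18 (2016).

\bibitem[El]{El} Y. Eliashberg, \emph{Unique holomorphically fillable contact structure on the $3$-torus}, Int. Math. Res. Not. (1996).

\bibitem[EM]{EM} Y. Eliashberg and E. Murphy, \emph{Making cobordisms symplectic}, J. Amer. Math. Soc. 36 (2023); arXiv:1504.06312.

\bibitem[EH]{EH} J. Etnyre and K. Honda, \emph{On symplectic cobordisms}, Math. Ann. 323 (2002); arXiv:math/0102162.

\bibitem[Gay]{Gay} D. Gay, \emph{Four-dimensional symplectic cobordisms containing three-handles}, Geom. Topol. 10 (2006), 1749--1759.

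\bibitem[GV]{GV} P. Ghiggini and J. Van Horn-Morris, \emph{Tight contact structures on the Brieskorn spheres $-\Sigma(2,3,6n-1)$ and contact invariants}, J. Reine Angew. Math. 718 (2016); arXiv:0910.2752.

\bibitem[Ho]{Ho} H. Hofer, \emph{Pseudoholomorphic curves in symplectizations with applications to the Weinstein conjecture in dimension three}, Invent. Math. 114 (1993).

\bibitem[Lin]{Lin} F. Lin, \emph{Exact Lagrangian caps of Legendrian knots}, J. Symplectic Geom. 14 (2016); arXiv:1309.5101.

\bibitem[LVW]{LVW} S. Lisi, J. Van Horn-Morris and C. Wendl, \emph{On symplectic fillings of spinal open book decompositions I: Geometric constructions}, arXiv:1810.12017.

\bibitem[MNW]{MNW} P. Massot, K. Niederkr\"uger and C. Wendl, \emph{Weak and strong fillability of higher dimensional contact manifolds}, Invent. Math. 192 (2013).

\bibitem[OS1]{OS1} P. Ozsv\'ath and Z. Szab\'o, \emph{Heegaard Floer homology and contact structures}, Duke Math. J. 129 (2005).

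\bibitem[OS2]{OS2} P. Ozsv\'ath and Z. Szab\'o, \emph{Holomorphic disks and genus bounds}, Geom. Topol. 8 (2004), 311--334.

\bibitem[Wa]{Wa} A. Wand, \emph{Tightness is preserved by Legendrian surgery}, Ann. of Math. 182 (2015).

\bibitem[We]{We} C. Wendl, \emph{Non-exact symplectic cobordisms between contact $3$-manifolds}, J. Differential Geom. 95 (2013); arXiv:1008.2456.

\end{thebibliography}

\end{document}
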